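\documentclass[reqno,centertags,a4paper,10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\langle} \newcommand{\rb}{\rangle}
\newcommand{\ls}{\lesssim}\newcommand{\gs}{\gtrsim}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{satz}{Theorem}

\begin{document}

\title[GWP at the scaling regularity for gKdV-3]
{Large data global well-posedness at the scaling regularity for the gKdV-3 equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the generalised Korteweg-de Vries equation of order three (gKdV-3) has a unique solution for all positive times for arbitrarily large real-valued data in the critical space $H^{-\frac16}(\R)$, under one condition at $x=+\infty$: the part of the datum with both position and frequency beyond $R$ is $O(e^{-A\sqrt{\log R}})$ along some sequence $R\to\infty$. This covers all compactly supported data in $H^{-\frac16}$, all data with an arbitrarily small polynomial weight, and all subcritical data.
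\end{abstract}

\maketitle

\section{Introduction}

The local theory of the Cauchy-problem for the generalised Korteweg-de Vries equation of order three (gKdV-3),
\begin{equation}\label{gkdv}
u_t+u_{xxx}+(u^4)_x=0,\hspace{1cm}u(0,x)=u_0(x),\quad x\in\R,
\end{equation}
has been understood for some time. After the results in $H^s$ of Kenig, Ponce, and Vega ($s\ge\frac1{12}$, \cite{KPV93}) and of Gr\"unrock ($s>-\frac16$, \cite{G05}), Tao \cite{T07} proved local well-posedness in the scale invariant space $\dot H^{-\frac16}$, and global well-posedness for small data in this space. Koch and Marzuola \cite{KM} gave a second proof and also treated small perturbations of a soliton. For \emph{large real-valued} data, conservation of the $L^2$-norm settles the range $s\ge0$, see \cite{G05}.

\vspace{0.3cm}

How far below $L^2$ the large data theory extends was asked by Linares and Ponce \cite{LP} and by Tao \cite[Remark 5.3]{T07}, who considered it unlikely that the available methods would come arbitrarily close to $s=-\frac16$. With the $I$-method of Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}, Gr\"unrock, Panthee, and Silva \cite{GPS} obtained $s>-\frac1{42}$, and Correia \cite{C} improved this to $s>-\frac1{24}$. Here we treat the scaling regularity itself. We prove that \eqref{gkdv} is well-posed for all positive times whenever $u_0\in H^{-\frac16}(\R\to\R)$ satisfies
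\begin{equation}\label{cond}
\liminf_{R\to\infty}\; e^{A\sqrt{\log R}}\,\big\|P_{>R}(1_{(R,\infty)}u_0)\big\|_{H^{-\frac16}}<\infty,
\end{equation}
where $A$ is an absolute constant and $P_{>R}$ is a projection onto the frequencies $|\xi|>R$. The norm in \eqref{cond} tends to zero for every $u_0\in H^{-\frac16}$, and the required rate is slower than any power of $R$. The size of $u_0$ is not restricted, and nothing beyond $H^{-\frac16}$ is assumed on any half line $(-\infty,R)$. In particular, \eqref{cond} holds in each of the following cases:
\begin{itemize}
\item[i)] $u_0\in H^{-\frac16}$ has compact support, or is square integrable near $+\infty$,
\item[ii)] $\lb x\rb^{\delta}u_0\in H^{-\frac16}$ for some $\delta>0$,
\item[iii)] $u_0\in H^s$ for some $s>-\frac16$.
\end{itemize}
The closest large data results in critical spaces without a conservation law that we know of concern other equations and other methods. See Beceanu, Deng, Soffer, and Wu \cite{BDSW} and Dodson \cite{D20} for Schr\"odinger equations, and Dodson \cite{D18} for the radial cubic wave equation.

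\vspace{0.3cm}

At the critical regularity, scaling leaves no power of the frequency to spare. We compensate for this in physical space. High frequencies travel rapidly to the left, so that after a short time the critically rough part of the solution is far away from the rest. Kato's exponential weights \cite{K83} show that it does not act back. The rest is controlled by an almost conservation law at frequency $N$, which holds up to the time $e^{c\log^2N}$. Its proof is an induction on frequency for bilinear estimates obtained from an interaction identity. This scheme is closest to that of Su and Zhao \cite{SZ} for the cubic Schr\"odinger equation at subcritical regularity, and it goes back to ideas of Planchon and Vega \cite{PV}, Dodson \cite{D12}, and Ifrim and Tataru \cite{IT}. It remains to control the rough part, which is constantly hit by radiation coming from the right. This is the main new step. We select a point near which the time-integrated local norms are small on all spatial scales. To the left of such a point, $u$ obeys the space-time bounds of a small solution, although there may be solitons on the other side.

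\vspace{0.3cm}

We do not prove global existence for \emph{every} element of $H^{-\frac16}$. The rate in \eqref{cond} is dictated by the time $e^{c\log^2N}$. We cannot exclude that waves arriving from $+\infty$, whose critical norm decays more slowly than this, hand over an infinite amount of mass to the nondispersive part of the solution in finite time. Our result shows that a blow-up could have no other source.

\section{Local theory, the long time estimates, and the main result}

Throughout, $K,L,M,N,\kappa,\lambda$ are powers of two and solutions are real-valued. We fix an even function $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. We also fix a smooth monotonic $\chi$ with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[1,\infty)$. Let $P_{\le R}$ be the Fourier multiplier with symbol $\varphi(\xi/R)$, $P_{>R}=1-P_{\le R}$ and $P_L=P_{\le L}-P_{\le L/2}$. We put $P^\kappa_L=P_L$ for $L>\kappa$ and $P^\kappa_\kappa=P_{\le\kappa}$, and define
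\[\|f\|_{H_\kappa}^2=\sum_{L\ge\kappa}L^{-\frac13}\|P^\kappa_Lf\|_{L^2}^2\sim\int(\kappa+|\xi|)^{-\frac13}|\widehat f(\xi)|^2d\xi,\qquad \|f\|_{Y_N}=N^{\frac16}\|f\|_{H_N}.\]
All of these are norms on $H:=H_1=H^{-\frac16}$, and $\|f\|_{Y_N}$ is the norm $\|I_Nf\|_{L^2}$ of the $I$-method, up to constants. For $N\ge1$ we have
\[\|f\|_H\ls\|f\|_{Y_N}\ls\min(\|f\|_{L^2},N^{\frac16}\|f\|_H).\]
The equation is invariant under $u^\lambda(t,x)=\lambda^{-\frac23}u(\lambda^{-3}t,\lambda^{-1}x)$, and
\begin{equation}\label{scal}
\|f^\lambda\|_{H_\kappa}=\|f\|_{H_{\lambda\kappa}},\qquad \|f^\lambda\|_{L^2}=\lambda^{-\frac16}\|f\|_{L^2}.
\end{equation}
Characteristic functions of half lines are bounded multipliers on $H^s$ for $|s|<\frac12$, see \cite{St}. By superposition and scaling it follows that, uniformly in $\kappa$,
\begin{equation}\label{BV}
\|bf\|_{H_\kappa}\ls(\|b\|_{L^\infty}+\operatorname{Var}b)\,\|f\|_{H_\kappa}.
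\end{equation}
This will often be used without mention.

Let $S(t)=e^{-t\partial_x^3}$ and let $J$ be a compact interval. The space $V^2(J)$ consists of the right continuous $f:J\to L^2$ for which
\[\|f\|_{V^2}^2=\sup_t\|f(t)\|_{L^2}^2+\sup_{t_0<\dots<t_n}\sum_k\|S(-t_k)f(t_k)-S(-t_{k-1})f(t_{k-1})\|_{L^2}^2\]
is finite. The space $U^p(J)$ is generated by the atoms $\sum_k1_{J_k}(t)S(t)f_k$, where the intervals $J_k$ partition $J$ and $\sum_k\|f_k\|_{L^2}^p\le1$, see \cite{HHK}. We set
\[\|u\|_{X_\kappa(J)}^2=\sum_{L\ge\kappa}L^{-\frac13}\|P^\kappa_Lu\|_{V^2(J)}^2,\qquad\|u\|_{Z_\kappa(J)}^2=\sum_{L\ge\kappa}L^{-\frac13}\|P^\kappa_Lu\|_{U^2(J)}^2,\]
and $X=X_1$, $Z=Z_1$. Local smoothing is measured by
\[\sigma_j(u,J)=\|\varphi(\cdot-j)u\|_{L^2(J;H^{\frac56})},\qquad j\in\mathbb Z.\]

The next four lemmas are proved in Sections 3 to 5. The first one is a variant of the local theory in \cite{T07} and \cite{KM}. We take $\eps_0<1$ so small that it serves in all of them.

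\begin{lemma}\label{lwp}
There is $\eps_0>0$ such that for $\|u_0\|_H<\eps_0$ the problem \eqref{gkdv} has a solution $u\in C([0,1];H)\cap Z([0,1])$. Any two of these solutions satisfy
\[\|u-\tilde u\|_{Z([0,1])}\ls\|u(0)-\tilde u(0)\|_H.\]
On any compact interval $J$, solutions in $C(J;H)\cap X(J)$ are determined by their initial values.
\end{lemma}

Since $\|u_0^\lambda\|_H\to0$ for $\lambda\to\infty$, every $u_0\in H$ has a unique maximal solution. If $u_0\in C_c^\infty$, this solution is global and continuous in every $H^k$ by \cite{KPV93}, and we call it \emph{smooth}. The second lemma limits the propagation to the right.

\begin{lemma}\label{dod}
Let $u,\tilde u$ be solutions as in Lemma \ref{lwp} and $z=e^x(u-\tilde u)$. If $z(0)\in H$, then
\[\sup_{0\le t\le1}\|z(t)\|_H+\|z\|_{L^2([0,1];H^{\frac56})}\ls\|z(0)\|_H.\]
\end{lemma}

The third lemma is the almost conservation law. It fixes the constant $A$ in \eqref{cond}.

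\begin{lemma}\label{long}
There are $A,\eps_1>0$ with the following property. Let $T\ge2$, $N\ge e^{A\sqrt{\log T}}$, and let $u$ be a smooth solution with $\|u(0)\|_{Y_N}\le\eps\le\eps_1$. Then
\[\sup_{0\le t\le T}\|u(t)\|_{Y_N}\ls\eps,\qquad\sum_{|j|\le D}\sigma_j(u,[0,T])^2\ls\eps^2D\quad\mbox{for all }D\ge T.\]
\end{lemma}

The fourth lemma controls the solution to the left of a good point, which we place at the origin.

\begin{lemma}\label{left}
There is $\eps_2>0$ with the following property. Let $1\le T\le\kappa^{-3}$, and let $u$ be a smooth solution with $\|u(t)\|_H<\eps_0$ on $[0,T]$. If $\|\chi u(0)\|_{H_\kappa}\le\eps\le\eps_2$ and
\begin{equation}\label{good}
\sum_{|j|\le\ell}\sigma_j(u,[0,T])^2\le\eps^2\ell\qquad\mbox{for }1\le\ell\le\kappa^{-1},
\end{equation}
then $\|\chi u\|_{X_\kappa([0,T])}\ls\eps$.
\end{lemma}

Together they give the following a priori estimate.

\begin{kor}\label{apriori}
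There are $\eps_3>0$ and $C_1\ge4$ with the following property. Let $T\ge2$, $D=C_1T$, $T\le\kappa^{-3}<8T$ and $N\ge e^{A\sqrt{\log T}}$. If $u_0\in H$ and
\begin{equation}\label{split}
\|1_{(-\infty,-D)}u_0\|_{H_\kappa}+\|1_{(-5D,\infty)}u_0\|_{Y_N}<\eps\le\eps_3,
\end{equation}
then the solution of \eqref{gkdv} exists on $[0,T]$, and $\|u(t)\|_H\ls\eps$ there.
\end{kor}

Proof: Condition \eqref{split} is open in $H$ and implies $\|u_0\|_H\ls\eps$. By density and Lemma \ref{lwp} we may assume that $u$ is smooth, and we have $\|u(t)\|_H\ls\eps$ on $[0,1]$. By continuity it suffices to prove the following: if $1\le T'\le T$ and $\|u(t)\|_H<\eps_0$ on $J=[0,T']$, then $\|u(t)\|_H\ls\eps$ on $J$.

Let $\tilde u$ be the smooth solution with datum $(1-\chi(\cdot+4D))u_0$. The $Y_N$-norm of this datum is $O(\eps)$, so Lemma \ref{long} gives
\begin{equation}\label{tilde}
\sup_J\|\tilde u(t)\|_H\ls\eps,\qquad\sum_{|j|\le3D}\sigma_j(\tilde u,J)^2\ls\eps^2D.
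\end{equation}
The function $z=e^{x+4D}(u-\tilde u)$ satisfies $\|z(0)\|_H\ls\eps$ by \eqref{BV}. Applying Lemma \ref{dod} on successive unit intervals, we obtain
\[\sup_J\|z(t)\|_H+\|z\|_{L^2(J;H^{\frac56})}\ls C^T\eps\]
with an absolute constant $C$. We choose $C_1$ so that $C^T\le e^D$. Then
\begin{equation}\label{diff}
\sup_J\|1_{(-3D,\infty)}(u-\tilde u)(t)\|_H+\sup_{j\ge-3D}\sigma_j(u-\tilde u,J)\ls\eps.
\end{equation}
Consequently $\sum_{|j|\le3D}\sigma_j(u,J)^2\ls\eps^2D$. By the weak type $(1,1)$ inequality for the Hardy-Littlewood maximal function on $\mathbb Z$, there is an integer $j_0\in[-\frac52D,-\frac32D]$ with
\[\sum_{|j-j_0|\le\ell}\sigma_j(u,J)^2\ls\eps^2\ell\qquad\mbox{for }1\le\ell\le\tfrac D2.\]
Put $\chi_0=\chi(\cdot-j_0)$. We have $\kappa^{-1}\le\frac D2$, and $\|\chi_0u_0\|_{H_\kappa}\ls\eps$ by \eqref{split}. Hence Lemma \ref{left} applies after a translation and gives $\|\chi_0u(t)\|_H\ls\eps$ on $J$. The remaining terms in
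\[u=\chi_0u+(1-\chi_0)\tilde u+(1-\chi_0)(u-\tilde u)\]
are bounded by \eqref{tilde} and \eqref{diff}.
$\hfill\Box$

\vspace{0.3cm}

We can now prove the main result.

\begin{satz}\label{main}
Let $u_0\in H^{-\frac16}(\R\to\R)$ satisfy \eqref{cond}. Then for every $T_*>0$ the problem \eqref{gkdv} has a unique solution $u\in C([0,T_*];H^{-\frac16})\cap X([0,T_*])$. The solution map into $C([0,T_*];H^{-\frac16})$ is defined and Lipschitz continuous on a neighbourhood of $u_0$ in $H^{-\frac16}$.
\end{satz}

Proof: Only existence has to be shown. Indeed, $u([0,T_*])$ is then compact in $H$, so that a single rescaling makes it small, and the remaining claims follow by iterating Lemma \ref{lwp}. In this proof constants may depend on $u_0$ and $T_*$.

By \eqref{cond} there is a sequence $R\to\infty$ along which
\begin{equation}\label{fg}
1_{(R,\infty)}u_0=f+g,\qquad\|f\|_{L^2}\ls R^{\frac16},\qquad\|g\|_H\ls e^{-A\sqrt{\log R}}.
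\end{equation}
This property survives a fixed rescaling, by \eqref{scal}. So we may assume that $\|u_0\|_H$ is so small that, for large $R$, Lemma \ref{lwp} provides solutions $u$, $u_1$, $u_2$ on $[0,1]$ with the data $u_0$, $f+g$, $f$. We choose
\[R^2\le\lambda<2R^2,\qquad T=\lambda^3T_*,\qquad E=5C_1T_*\lambda^2,\]
take $D$ and $\kappa$ as in Corollary \ref{apriori}, and let $N$ be the least power of two with $N\ge e^{A\sqrt{\log T}}$. Then $\lambda E=5D$ and $\lambda\kappa\sim1$. For large $R$ we have $\log T\le9\log R$, hence $N^{\frac16}\|g\|_H=o(1)$. All $o$-symbols refer to $R\to\infty$.

Lemma \ref{lwp} and the conservation of the $L^2$-norm give, for $0\le t\le1$,
\[\|(u_1-u_2)(t)\|_H\ls\|g\|_H,\qquad\|u_2(t)\|_{L^2}\le\|f\|_{L^2}=o(\lambda^{\frac16}).\]
Lemma \ref{dod}, translated by $R$, gives
\[\|u-u_1\|_{L^2([0,1]\times(R,\infty))}\ls\|e^{x-R}1_{(-\infty,R)}u_0\|_H\ls1.\]
Since $u\in Z([0,1])$, the numbers $c_L=L^{-\frac16}\|P^1_Lu\|_{U^2}$ tend to zero. By Kato's smoothing effect, see \eqref{lin} below,
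\[\|u\|_{L^2([0,1]\times(-E,E))}\ls\sum_{L\ge1}\min(1,E^{\frac12}L^{-1})L^{\frac16}c_L=o(E^{\frac1{12}})=o(\lambda^{\frac16}).\]
Therefore we can pick $t_1\in[0,1]$, depending on $R$, at which the first three terms in
\[1_{(-E,\infty)}u=1_{(-E,R)}u+1_{(R,\infty)}(u-u_1)+1_{(R,\infty)}u_2+1_{(R,\infty)}(u_1-u_2)\]
are $o(\lambda^{\frac16})$ in $L^2$. The last term is $o(N^{-\frac16})$ in $H$. For $w_0=u(t_1)^\lambda$ it follows from \eqref{scal} that
\[\|1_{(-5D,\infty)}w_0\|_{Y_N}=o(1).\]
Moreover
\[\|1_{(-\infty,-D)}w_0\|_{H_\kappa}\ls\|1_{(-\infty,-E/5)}u(t_1)\|_H=o(1),\]
because $u([0,1])$ is compact in $H$ and the multipliers $1_{(-\infty,-E/5)}$ tend to zero strongly. For large $R$, Corollary \ref{apriori} thus yields a solution on $[0,T]$ with datum $w_0$. Undoing the scaling, we have continued $u$ up to the time $t_1+T_*$.
$\hfill\Box$

\vspace{0.3cm}

The symmetry $(t,x)\mapsto(-t,-x)$ gives the same result for negative times, under the corresponding condition at $-\infty$. Regularity in $H^s$, $-\frac16<s\le0$, persists by Corollary \ref{four} below with $\omega_L=L^{s+\frac16}$. Membership in $\dot H^{-\frac16}$ persists as well, since $u\in L^6_{xt}$ locally in time. Finally, without assuming \eqref{cond}, Lemma \ref{long} with $N^{\frac16}\sim\eps_1/\delta$ shows that all data of small norm $\delta$ in $H^{-\frac16}$ have lifespan at least $e^{c\log^2\delta}$.

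\section{The five-linear estimate and its local consequences}

We write $\D F(t)=\int_{t_0}^tS(t-s)F(s)ds$, where $t_0$ is the left endpoint of $J$. The following facts are taken from \cite[Section 2]{HHK}.
\begin{itemize}
\item[(U1)] $U^2\subset V^2\subset U^p\subset L^\infty_tL^2_x$ for $p>2$. Fourier multipliers in $x$ with bounded symbols act boundedly on these spaces.
\item[(U2)] For $F\in L^1(J;L^2)$ we have $\|\D F\|_{U^2}\ls\sup\{|\iint F\phi|:\|\phi\|_{V^2}\le1\}$, and the same holds with $U^2$ and $V^2$ interchanged.
\item[(U3)] Linear and bilinear $L^p_{xt}$-estimates for free solutions extend to $U^p$.
\item[(U4)] A linear operator with norms at most $C_2$ on $U^2$ and $C_4\ge C_2$ on $U^4$ has norm $\ls C_2(1+\log(C_4/C_2))$ on $V^2$.
\item[(U5)] A smooth projection $Q$ onto $|\tau-\xi^3|\le\mu$ is bounded on $V^2(\R)$, and $\|(1-Q)f\|_{L^2_{xt}}\ls\mu^{-\frac12}\|f\|_{V^2}$.
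\end{itemize}
A function on $J\times\R$ is called a \emph{block of frequency} $L$, if its Fourier transform in $x$ is supported in $\frac L2\le|\xi|\le2L$. When $|J|\le\kappa^{-3}$, we also admit \emph{lowest blocks}, which are supported in $|\xi|\le2\kappa$. They are assigned the frequency $\kappa$, and all other blocks then have larger frequencies. For blocks we have
\begin{equation}\label{lin}
L^{\frac16}\|f\|_{L^6_{xt}}+\|f\|_{L^8_{xt}}\ls\|f\|_{V^2},\qquad\|f\|_{L^\infty_xL^2_t}\ls L^{-1}\|f\|_{U^2}.
\end{equation}
These are the Strichartz and smoothing estimates of \cite{KPV91}. For lowest blocks the first and the last bound follow from the inequalities of H\"older and Bernstein. By the Littlewood-Paley inequality, $X_\kappa\subset L^6_{xt}$. For free solutions $f,g$ we use the bilinear estimate
\begin{equation}\label{bil}
\|fg\|_{L^2_{xt}}\ls\Gamma\,\|f(0)\|_{L^2}\|g(0)\|_{L^2},
\end{equation}
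which is valid if their frequencies satisfy $|\xi_1^2-\xi_2^2|\ge\Gamma^{-2}$, see \cite[Lemma 1]{G05} and \cite{T07}. If a frequency projection is applied to $fg$, this condition is needed only when $\xi_1+\xi_2$ lies in the support of its symbol.

Let $b\in C_c^\infty(\R)$, and let $f_L$, $L\ge1$, be blocks, where a lowest block with $\kappa=1$ is allowed if $|J|\le1$. By \eqref{lin} we have $\|bf_L\|_{L^2_tH^k}\ls L^{k-1}\|f_L\|_{U^2}$ for $k=0$ and $k=2$. Schur's test then gives
\begin{equation}\label{smooth}
\Big\|b\sum_Lf_L\Big\|_{L^2(J;H^s)}^2\ls\sum_LL^{2s-2}\|f_L\|_{U^2}^2,\qquad0<s<2.
\end{equation}
Taking $s=\frac76$ and using (U2), we obtain for $G$ supported in $|x|\le2$
\begin{equation}\label{dual}
\sum_{L>1}L^{-\frac13}\|P_L\D G\|_{V^2(J)}^2\ls\|G\|_{L^2(J;H^{-\frac76})}^2.
\end{equation}
If $|J|\le1$, the left hand side may be replaced by $\|\D G\|_{X(J)}^2$.

Estimates like the first part of the next lemma underlie \cite{T07} and \cite{KM}. We give a proof, because the precise form is needed.

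\begin{lemma}\label{five}
Let $f_1,\dots,f_5$ be blocks of frequencies $L_1\le\dots\le L_5$.

a) With $c_j=L_j^{-\frac16}\|f_j\|_{V^2}$ we have
\begin{equation}\label{5lin}
\Big|\iint\prod_{j=1}^5f_j\Big|\ls L_5^{-\frac23}\Big(\frac{L_1}{L_5}\Big)^{\frac1{12}}\prod_{j=1}^5c_j.
\end{equation}

b) Suppose that there is no lowest block, and put $c_j=L_j^{-\frac16}\|f_j\|_{U^2}$. Then \eqref{5lin} remains true if the integrand is multiplied by a function $a(t,x)$ with $|a|\le1$, whose Fourier transform in $x$ is supported in $|\xi|\le L_5/64$.
\end{lemma}

Proof: By scaling and homogeneity let $L_5=1$ and $c_j=1$, so that $\|f_j\|_{L^6_{xt}}\ls1$. If there is a lowest block and $\kappa>2^{-12}$, then $|J|\ls1$ and the claim follows from H\"older's and Bernstein's inequalities. In all other cases the integral vanishes unless $L_4\ge\frac1{16}$.

a) Suppose that the frequency supports of a pair $f_i,f_k$ admit the estimate \eqref{bil} with constant $\Gamma$. We interpolate it with the $L^3_{xt}$-bound for the product, which follows from \eqref{lin}, and apply (U3) and (U1). This gives
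\begin{equation}\label{pair}
\|f_if_k\|_{L^q_{xt}}\ls\big(\Gamma(L_iL_k)^{\frac16}\big)^\vartheta,\qquad\frac1q=\frac\vartheta2+\frac{1-\vartheta}3,\quad0<\vartheta<1.
\end{equation}
We use \eqref{pair} with $\vartheta=\frac{19}{20}$ for one pair and with $\vartheta=\frac1{20}$ for a second pair, and put the fifth factor into $L^6_{xt}$. If the first pair contains $f_1$ and has $\Gamma\ls1$, and the second one has $\Gamma\ls L_1^{-\frac32}$, the resulting bound is $L_1^{\frac{19}{120}-\frac9{120}}=L_1^{\frac1{12}}$, as required. There are three cases.

i) $L_2\le2^{-8}$. The pairs $(f_1,f_5)$ and $(f_2,f_4)$ both have $\Gamma\ls1$.

ii) $L_1\le2^{-12}$ and $L_2>2^{-8}$. Here $f_1$ can be paired with any other factor, with $\Gamma\ls1$. If $f_1$ is a lowest block, any two of the other factors have $\Gamma\ls|J|^{\frac12}\le L_1^{-\frac32}$, and we are done. Otherwise we split $f_2,\dots,f_5$ according to the signs of their frequencies. These signs cannot all be equal, so after relabelling $f_2$ and $f_3$ have opposite signs. With $P=P_{\le L_1/16}$ we write
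\[f_2f_3f_4f_5=(1-P)(f_2f_3)\cdot f_4f_5+P(f_2f_3)\cdot(1-P)(f_4f_5)+P(f_2f_3)\cdot P(f_4f_5).\]
The last term is orthogonal to $f_1$. So is the second one, unless $f_4$ and $f_5$ have opposite signs. For a pair with opposite signs, followed by $1-P$, we have $|\xi_i^2-\xi_k^2|\gs L_1$, hence $\Gamma\ls L_1^{-\frac12}$. This settles the first term. It also settles the second one, since $P(f_2f_3)$ is an average of translates of $f_2f_3$.

iii) $L_1>2^{-12}$. We split each factor into $O(1)$ pieces with frequencies in intervals of a small fixed length $\delta$. Consider five pieces with nonvanishing contribution, and label the centres of their intervals so that $|\xi_1|\le\dots\le|\xi_5|$. Then $\sum\xi_j=O(\delta)$. If both $|\xi_4|-|\xi_1|$ and $|\xi_5|-|\xi_2|$ exceed $10\delta$, we have two pairs with $\Gamma\ls1$. If not, four of the moduli equal $r+O(\delta)$ for some $r\sim1$. The remaining modulus is not small, so it equals $2r+O(\delta)$ or $4r+O(\delta)$. In both cases $|\sum\xi_j^3|\ge6r^3-O(\delta)\gs1$. We extend the $f_j$ by zero and use (U5) with a small $\mu\sim1$, for which $\iint\prod Qf_j=0$. Each remaining term contains a factor $(1-Q)f_j$. This factor is estimated in $L^2_{xt}$, and the other four in $L^8_{xt}$.

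b) It suffices to find one pair with $\Gamma\ls1$. This pair is estimated in $L^2_{xt}$ by \eqref{bil} and (U3), the other three factors in $L^6_{xt}$, and $a$ in $L^\infty_{xt}$. If $L_1\le\frac1{16}$, the pair $(f_1,f_5)$ gives the bound $L_1^{\frac16}$. Otherwise we split as in iii). Five real numbers whose moduli equal $r+O(\delta)$, $r\ge\frac12$, have a sum of modulus at least $\frac12-O(\delta)>\frac1{64}$. Hence in every nonvanishing term two of the moduli differ by more than $10\delta$.
$\hfill\Box$

\vspace{0.3cm}

Given weights $\omega_L>0$ with $\omega_L\le\omega_{2L}\le2\omega_L$, we denote by $X^\omega_\kappa$ and $Z^\omega_\kappa$ the spaces obtained by inserting the factor $\omega_L^2$ into the sums defining $X_\kappa$ and $Z_\kappa$.

\begin{kor}\label{four}
Let $|J|\le\kappa^{-3}$ and $u_1,\dots,u_4\in X^\omega_\kappa(J)$. Then
\[\|\D\partial_x(u_1u_2u_3u_4)\|_{Z^\omega_\kappa}\ls\sum_{i=1}^4\|u_i\|_{X^\omega_\kappa}\prod_{j\ne i}\sup_{L\ge\kappa}L^{-\frac16}\|P^\kappa_Lu_j\|_{V^2}.\]
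For $\kappa=1$ the same holds without the derivative.
\end{kor}

Proof: We estimate $L^{-\frac16}\|P^\kappa_L\D\partial_x(u_1u_2u_3u_4)\|_{U^2}$ by (U2), and decompose the $u_j$ into blocks. Let $M$ be the largest of their four frequencies, belonging to $u_i$, and let $M_1,M_2,M_3$ be the others. We may assume $M\ge L/16$. The block $\partial_xP^\kappa_L\phi$ has $V^2$-norm $\ls L$. So \eqref{5lin} bounds each term by
\[\Big(\frac LM\Big)^{\frac23}\prod_{k=1}^3\Big(\frac{M_k}M\Big)^{\frac1{36}}\]
times the product of the four numbers $c_j$ of the blocks. Summation over the $M_k$ leaves
\[\sum_{M\ge L/16}\Big(\frac LM\Big)^{\frac23}M^{-\frac16}\|P^\kappa_Mu_i\|_{V^2}\]
times the three suprema. Since $\omega_L\ls\omega_M$, Young's inequality concludes the proof.
$\hfill\Box$

\vspace{0.3cm}

Proof of Lemma \ref{lwp}: Existence and the Lipschitz bound follow from Corollary \ref{four}, with $\kappa=1$ and $\omega=1$, by the contraction principle. If $u\in X(J)$, then $\|u\|_{X_\kappa(J)}\to0$ for $\kappa\to\infty$. So Corollary \ref{four} with large $\kappa$ gives uniqueness on successive intervals of length $\kappa^{-3}$.
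$\hfill\Box$

\vspace{0.3cm}

Proof of Lemma \ref{dod}: By truncating and mollifying the data we may assume that $u$ and $\tilde u$ are smooth solutions. Then $z\in C^1([0,1];H^k)$ for all $k$, by Kato's weighted energy estimates \cite{K83} and interpolation. With $W=u^3+u^2\tilde u+u\tilde u^2+\tilde u^3$ we have
\[z_t+(\partial_x-1)^3z+(\partial_x-1)(Wz)=0.\]
We define
\[G(t)=z(0)-\int_0^tS(-s)(\partial_x-1)(Wz)(s)\,ds\]
for $0\le t\le1$, and $G(t)=0$ for $t<0$. By Corollary \ref{four},
\[\|S(t)G\|_X\ls\|z(0)\|_H+\eps_0^3\|z\|_X.\]
With $m(r)=\exp(r(3\partial_x^2-3\partial_x+1))$, Duhamel's formula takes the form
\[S(-t)z(t)=m(1)G(t)+\int_0^1m'(r)\big(G(t-r)-G(t)\big)dr.\]
On the range of $P^1_L$ the operators $m(1)$ and $m'(r)$ have norms $\ls L^{-1}$ and $\ls L^2e^{-rL^2/2}$, respectively. Summing over time steps of length $r$, we also see that
\[\|P^1_L(G(\cdot-r)-G)\|_{L^2([0,1]\times\R)}\ls r^{\frac12}\|P^1_LS(t)G\|_{V^2}.\]
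Hence $\|P^1_Lz\|_{V^2}+L\|P^1_Lz\|_{L^2_{xt}}\ls\|P^1_LS(t)G\|_{V^2}$. We square, multiply by $L^{-\frac13}$ and sum. For small $\eps_0$ the term $\eps_0^3\|z\|_X$ is absorbed.
$\hfill\Box$

\section{Almost conservation by induction on frequency}

This section contains the proof of Lemma \ref{long}. Two absolute constants $C_0$ and $B_0\ge16$, the latter a power of two, will be determined below. We put
\[B=64B_0,\qquad K_j=B^j,\qquad\tau_j=2^{j(j-1)/2}.\]
Changing $N$ by a bounded factor and taking $A$ large, we may assume that $N=K_n$ and $T\le\tau_n$ for some $n\ge1$. With $\omega_L=\min(L,N)^{\frac16}$ we have
\[\|f\|_{Y_N}^2\sim\sum_{L\ge1}\omega_L^2L^{-\frac13}\|P^1_Lf\|_{L^2}^2.\]
By continuity we may assume that $\|u(t)\|_{Y_N}\le2\eps$ on an interval $[0,T']\subset[0,T]$, provided we improve this bound.

We claim that the following holds for $0\le j\le n$, $K=K_j$, $v=P_{\le K}u$, and all intervals $J\subset[0,T']$ with $|J|\le\tau_j$:
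\begin{equation}\label{Ha}
\sum_{L>K}\omega_L^2L^{-\frac13}\|P_Lu\|_{U^2(J)}^2\le C_0^2\eps^2,
\end{equation}
and, for every free solution $\phi$ which is a block of frequency $L\ge B_0K$,
\begin{equation}\label{Hb}
\|v\phi\|_{L^2(J\times\R)}\le C_0\eps L^{-1}\|\phi(0)\|_{L^2}.
\end{equation}
For $j=0$, Lemma \ref{lwp} and Corollary \ref{four} give $\|u\|_{Z_1^\omega(J)}\ls\eps$. This implies \eqref{Ha}, and by \eqref{bil} also \eqref{Hb}. Now suppose that the claim holds for some $j<n$. We put
\[\bar K=BK,\qquad\bar v=P_{\le\bar K}u,\qquad\mathcal R=\partial_x\big(P_{\le\bar K}(u^4)-\bar v^4\big).\]

\emph{Step 1: The errors on short intervals.} In this step and the next, implicit constants may depend on $C_0$ and $B$. Let $|J|\le\tau_j$, and let $f$ be a block of frequency $L\ge B_0K$. The bound \eqref{Hb} extends to $U^2$, and trivially $\|vf\|_{L^2_{xt}}\ls\eps\tau_j^{\frac12}L^{\frac12}\|f\|_{U^4}$. Since $\log\tau_j\ls\log^2L$, (U4) gives
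\begin{equation}\label{Hc}
\|vf\|_{L^2(J\times\R)}\ls\eps L^{-1}\log^2L\;\|f\|_{V^2}.
\end{equation}
We decompose $u=v+\sum_{L>K}P_Lu$ and assign to $v$ the frequency $K$ and the number $c=\eps K^{-\frac16}$. By \eqref{Ha}, the numbers $c$ of the blocks $P_Lu$ are also $\ls\eps K^{-\frac16}$.

Both parts of Lemma \ref{five} remain true, with an additional factor $\log^4(2K)$, if some of the $f_i$ are translates of $v$ and $L_5\ge16B_0K$. Indeed, we may again assume $L_4\ge L_5/16$, so that \eqref{Hc} applies to $f_4$ and $f_5$. If only $f_1$ is a translate of $v$, then
\[\|f_1f_5\|_{L^2_{xt}}\prod_{i=2}^4\|f_i\|_{L^6_{xt}}\ls L_5^{-\frac23}\Big(\frac K{L_5}\Big)^{\frac16}\log^2L_5\prod_{i=1}^5c_i.\]
If $f_1$ and $f_2$ are, we use $\|f_3\|_{L^\infty_{xt}}\ls L_3^{\frac23}c_3$, which also holds for $v$, and obtain
\[\|f_1f_5\|_{L^2_{xt}}\|f_2f_4\|_{L^2_{xt}}\|f_3\|_{L^\infty_{xt}}\ls L_5^{-\frac23}\Big(\frac K{L_5}\Big)^{\frac13}\log^4L_5\prod_{i=1}^5c_i.\]
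Both bounds suffice, as $\log^4L_5\ls\log^4(2K)(L_5/K)^{\frac1{12}}$.

Let $\gamma=K^{-\frac12}\log^4(2K)$. For output frequencies $L>\bar K$, the proof of Corollary \ref{four} and \eqref{Ha} now give
\begin{equation}\label{E1}
\Big(\sum_{L>\bar K}\omega_L^2L^{-\frac13}\|P_L\D\partial_x(u^4)\|_{U^2(J)}^2\Big)^{\frac12}\ls\gamma\eps^4.
\end{equation}
Next, let $a(t,x)$ be bounded, with Fourier transform in $x$ supported in $|\xi|\le\bar K/256$. Then
\begin{equation}\label{E2}
\Big|\int_J\int a\,\bar v\,\mathcal R\,dx\,dt\Big|\ls\gamma\eps^5\|a\|_{L^\infty}.
\end{equation}
To see this, write $\bar v^4=P_{\le8\bar K}(\bar v^4)$ and decompose all five copies of $u$ as above. The two parts of $\mathcal R$ cancel when its four factors have frequencies at most $\bar K/8$. So only terms with $L_5\ge\bar K/4=16B_0K$ remain. The operators $\partial_xP_{\le\bar K}$ and $\partial_xP_{\le8\bar K}$ are convolutions with kernels of $L^1$-norm $\ls\bar K$. Each term is therefore a superposition of integrals to which part b) of Lemma \ref{five}, extended as above, applies. Summation gives the bound $\bar K^{\frac13}\log^4(2K)(\eps K^{-\frac16})^5\|a\|_{L^\infty}$, which is \eqref{E2}.

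\vspace{0.2cm}

\emph{Step 2: Longer intervals.} An interval of length at most $\tau_{j+1}$ is a union of at most $2^j\le K^{\frac13}$ intervals of length at most $\tau_j$, and $K^{\frac13}\gamma\ls1$. By the triangle inequality, \eqref{E1} and \eqref{E2} hold for $|J|\le\tau_{j+1}$ with $\gamma$ replaced by $1$. Duhamel's formula and \eqref{E1} give \eqref{Ha} for $j+1$, if $C_0$ is large and $\eps$ is small.

\vspace{0.2cm}

\emph{Step 3: The interaction identity.} Since $\bar v_t+\bar v_{xxx}+(\bar v^4)_x=-\mathcal R$, we have Kato's identity
\begin{equation}\label{kato}
\frac d{dt}\int a\bar v^2dx=\int(a_t+a_{xxx})\bar v^2-a_x\big(3\bar v_x^2-\tfrac85\bar v^5\big)-2a\bar v\mathcal R\;dx.
\end{equation}
Let $\theta_0$ be the convolution of $\lb x\rb^{-2}$ with a fixed even Schwartz function, which is nonnegative, nonzero, and has Fourier support in $|\xi|\le\frac1{256}$. Then $\theta_0\sim\lb x\rb^{-2}$, and $\Theta(x)=\int_0^x\theta_0$ is bounded. Put $\theta=\bar K\theta_0(\bar K\cdot)$.

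Let $\phi$ be a free solution and a block of frequency $L\ge B_0\bar K$. We may assume that $\phi$ is real and $\|\phi(0)\|_{L^2}=1$. We choose $a=\Theta(\bar K\cdot)*\phi^2$, with convolution in $x$. This weight is admissible in \eqref{E2}, and $\|a\|_{L^\infty}\ls1$. From $(\phi^2)_t+(\phi^2)_{xxx}=3(\phi_x^2)_x$ we get
\[a_t+a_{xxx}=3\,\theta*\phi_x^2,\qquad a_x=\theta*\phi^2.\]
Any weight $\rho=\theta*h$ with $h\ge0$ satisfies $\rho(x+y)\ls\lb\bar Ky\rb^2\rho(x)$. Hence
\[\|k*g\|_{L^2(\rho\,dx)}\ls\|\lb\bar Ky\rb k(y)\|_{L^1}\|g\|_{L^2(\rho\,dx)}.\]
We apply this to the convolution kernels which map $\phi_x$ to $\phi$ and $\bar v$ to $\bar v_x$. With
\[\Lambda=\int(\theta*\phi^2)\bar v^2dx=\int(\theta*\bar v^2)\phi^2dx\]
we obtain
\[\int(\theta*\phi_x^2)\bar v^2dx\gs L^2\Lambda,\qquad\int(\theta*\phi^2)\bar v_x^2dx\ls\bar K^2\Lambda.\]
Moreover $\|\bar v\|_{L^2}\ls\eps$, so that $\|\bar v\|_{L^\infty}^3\ls\bar K^2$. None of these constants depends on $B$ or $C_0$. For a large absolute constant $B_0$, \eqref{kato} therefore gives
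\[L^2\Lambda\le C\Big(\frac d{dt}\int a\bar v^2dx+2\int a\bar v\mathcal R\,dx\Big).\]
We integrate over an interval $J$ with $|J|\le\tau_{j+1}$ and use Step 2. For small $\eps$ we find $L^2\int_J\Lambda\,dt\ls\eps^2$ with an absolute constant. Finally, $\bar v=k*\bar v$ for a kernel $|k|\ls\theta$, so that $\bar v^2\ls\theta*\bar v^2$ pointwise. This proves \eqref{Hb} for $j+1$, if $C_0$ is large, and completes the induction.

\vspace{0.2cm}

\emph{Step 4: Conclusion.} We use Step 2 with $j=n-1$, so that $\bar K=N$ and we may take $J=[0,T']$. By \eqref{kato} and \eqref{E2} with $a=1$, the quantity $\|P_{\le N}u(t)\|_{L^2}^2$ changes by $O(\eps^5)$ on $J$. By \eqref{E1}, so does $\sum_{L>N}(N/L)^{\frac13}\|P_Lu(t)\|_{L^2}^2$. Hence $\|u(t)\|_{Y_N}^2\le\eps^2+O(\eps^5)$. This improves our assumption, and we may take $T'=T$.

For the second assertion we use \eqref{kato} and \eqref{E2} with $a=\Theta(x/D)$. As $D\ge T$, they give
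\[\int_0^T\int a_x\big(3\bar v_x^2-\tfrac85\bar v^5\big)dx\,dt\ls\eps^2,\]
and clearly $\int_0^T\int a_x\bar v^2dx\,dt\ls\eps^2$. On any unit interval $I$ the weight $a_x$ is comparable to a constant, and
\[\int_I|\bar v|^5dx\ls\|\bar v\|_{L^2(I)}^{\frac72}\|\bar v\|_{H^1(I)}^{\frac32}\ls\eps^3\|\bar v\|_{H^1(I)}^2.\]
So the quintic term is absorbed, and $\int_0^T\int a_x(\bar v_x^2+\bar v^2)dx\,dt\ls\eps^2$. Since $a_x\gs D^{-1}$ for $|x|\le D+2$, it follows that
\[\sum_{|j|\le D}\sigma_j(\bar v,[0,T])^2\ls\eps^2D.\]
For the high frequencies, \eqref{smooth} and \eqref{Ha} give $\sigma_j(P_{>N}u,[0,T])\ls\eps$ for every $j$.
$\hfill\Box$

\section{The solution to the left of a good point}

It remains to prove Lemma \ref{left}. For a smooth function $b=b(x)$ the equation gives
\begin{equation}\label{Fb}
F[b]:=(\partial_t+\partial_x^3)(bu)+\partial_x(bu^4)=G[b]+b'u^4,
\end{equation}
where $G[b]=3(b'u)_{xx}-3(b''u)_x+b'''u$. Thus $U=\chi u$ solves
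\[U_t+U_{xxx}+(U^4)_x=F:=F[\chi]+\partial_x\big((\chi^4-\chi)u^4\big).\]
We shall show that
\begin{equation}\label{goal}
\|\D F\|_{X_\kappa([0,T])}\ls\eps.
\end{equation}
Corollary \ref{four} then gives $\|U\|_{X_\kappa([0,t])}\ls\eps+\|U\|_{X_\kappa([0,t])}^4$ for $0<t\le T$. As $U$ is smooth, this norm is continuous in $t$ and tends to $\|U(0)\|_{H_\kappa}$ for $t\to0$. So the lemma follows from \eqref{goal}.

We shall use the embeddings $H^{\frac13}\subset L^6$ and $L^{\frac32}\subset H$. From $\|h\|_{H^{\frac13}}^2\ls\|h\|_H\|h\|_{H^{\frac56}}$ and $\|u(t)\|_H<1$ we get
\begin{equation}\label{quart}
\|u^4\|_{L^1(J;L^{\frac32}(j-1,j+1))}\ls\sigma_j(u,J)^2.
\end{equation}

\emph{Step 1: Frequencies above $1$.} Let $\alpha(J)^2=\sum_{|j|\le1}\sigma_j(u,J)^2$, so that $\alpha([0,T])\le\eps$. If $b$ is a fixed function with $b'$ supported in $[-2,2]$, then
\begin{equation}\label{src}
\|G[b]\|_{L^2(J;H^{-\frac76})}\ls\alpha(J),\qquad\|b'u^4\|_{L^1(J;H)}\ls\alpha(J)^2.
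\end{equation}
By \eqref{dual} and Minkowski's inequality, the frequencies $L>1$ of $\D F[\chi]$ contribute $O(\eps)$ to \eqref{goal}.

For the second part of $F$ we divide $[0,T]$ into intervals $J_k$ with lengths in $[\frac12,1]$. On each of them $\|u\|_{X(J_k)}\ls\eps_0$ by Lemma \ref{lwp}. Let $y=bu$, where $b=\varphi$ or $b=\chi^4-\chi$. By \eqref{Fb},
\[y_t+y_{xxx}+\partial_x(yu^3)=F[b].\]
There is a time in $J_k$ at which $\|y\|_H\ls\alpha(J_k)$. We start Duhamel's formula at this time, and use Corollary \ref{four}, \eqref{dual} and \eqref{src}. This gives
\[\|y\|_{X(J_k)}\ls\alpha(J_k)+\eps_0^3\|y\|_{X(J_k)},\]
hence $\|y\|_{X(J_k)}\ls\alpha(J_k)$. Now $(\chi^4-\chi)u^4=((\chi^4-\chi)u)(\varphi u)^3$. We apply Corollary \ref{four} on each $J_k$ and add up, which gives
\[\big\|\D\partial_x\big((\chi^4-\chi)u^4\big)\big\|_{X([0,T])}\ls\sum_k\alpha(J_k)^4\le\eps^4.\]

\emph{Step 2: Frequencies below $1$.} Let $\kappa\le K\le1$ and $P=P^\kappa_K$. To obtain \eqref{goal} it suffices to prove
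\begin{equation}\label{low}
\|P\D F\|_{V^2([0,T])}\ls\eps K^{\frac12}\log\tfrac2K.
\end{equation}
Here the larger scales in \eqref{good} come into play. By \eqref{good} and \eqref{quart}, on $[0,T]\times[-L^{-1},L^{-1}]$ with $\kappa\le L\le1$ we have
\begin{equation}\label{win}
\|u\|_{L^2_tL^1_x}+\|u\|_{L^1_xL^2_t}+\|u^4\|_{L^1_{xt}}\ls\eps L^{-1}.
\end{equation}
We also use Bernstein's inequality $\|Ph\|_{L^2}\ls K^{\frac12}\|h\|_{L^1}$. It shows at once that $P\partial_x((\chi^4-\chi)u^4)$ is $O(\eps K^{\frac32})$ in $L^1_tL^2_x$, which is admissible.

In $F[\chi]$ we widen the cut-off step by step. With $\chi_L(x)=\chi(Lx)$ and $b_L=\chi_{2L}-\chi_L$ we have
\[F[\chi]=F[\chi_K]+\sum_{K\le L<1}F[b_L].\]
For $\|\phi\|_{U^2}\le1$, the estimates \eqref{lin} and \eqref{win} give
\[\Big|\iint G[\chi_K]\,P\phi\Big|\ls K^3\cdot\eps K^{-1}\cdot K^{-1}=\eps K.\]
Moreover $\|P(\chi_K'u^4)\|_{L^1_tL^2_x}\ls\eps K^{\frac12}$. By (U2), the term $F[\chi_K]$ is admissible.

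For the terms $F[b_L]$ we need an elementary inequality. If $(\partial_t+\partial_x^3)g=h_1+h_2$ on $[0,T]$, then for every $\delta>0$
\begin{equation}\label{interp}
\|g-S(t)g(0)\|_{V^2}\ls\delta^{-\frac12}\|g\|_{L^2_{xt}}+\delta^{\frac12}\|h_1\|_{L^2_{xt}}+\|h_2\|_{L^1_tL^2_x}.
\end{equation}
Indeed, on an interval $I$ with $|I|\le\delta$ the total variation of $S(-t)g$ is at most
\[V_I=\delta^{\frac12}\|h_1\|_{L^2(I;L^2)}+\|h_2\|_{L^1(I;L^2)}.\]
This settles the case $T\le\delta$. Otherwise we divide $[0,T]$ into intervals $I$ with lengths in $[\frac\delta2,\delta]$. On each of them
\[s_I:=\sup_I\|g(t)\|_{L^2}\ls\delta^{-\frac12}\|g\|_{L^2(I;L^2)}+V_I,\]
and $\|g\|_{V^2}^2\ls\sum_I(s_I^2+V_I^2)$. This proves \eqref{interp}.

We apply \eqref{interp} with $\delta=L^{-3}$ and
\[g=P(b_Lu),\qquad h_1=PG[b_L],\qquad h_2=P\big(b_L'u^4-\partial_x(b_Lu^4)\big).\]
The function $b_L$ is supported in $[-L^{-1},L^{-1}]$, its $k$-th derivative is $O(L^k)$, and $K\le L$. So \eqref{win} yields
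\[\|g\|_{L^2_{xt}}\ls\eps K^{\frac12}L^{-1},\qquad\|h_1\|_{L^2_{xt}}\ls\eps K^{\frac12}L^2,\qquad\|h_2\|_{L^1_tL^2_x}\ls\eps K^{\frac12}.\]
The last bound also holds for $P\partial_x(b_Lu^4)$ alone. Since
\[P\D F[b_L]=g-S(t)g(0)+\D P\partial_x(b_Lu^4),\]
we conclude that $\|P\D F[b_L]\|_{V^2}\ls\eps K^{\frac12}$. There are $O(\log\frac2K)$ values of $L$, and \eqref{low} follows. This completes the proof of Lemma \ref{left}, and with it that of Theorem \ref{main}.
$\hfill\Box$

\end{document}
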